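\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{teor}{Theorem}
\newtheorem*{co}{Corollary}
\newtheorem*{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}
\title[Rotating SQG patches]{Boundary regularity of rotating SQG patches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider rotating patches (V-states) of the generalized surface
quasi-geostrophic equations with $1\le\alpha<2$, without assuming
closeness to a disc, symmetry or any extremal property. A chord-arc
boundary, and in particular a Lipschitz one, is real analytic. For the
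SQG equation the same holds for every quasicircle. A boundary which is
only Ahlfors regular is analytic near every point at which the patch
does not have density $0$ or $1$. Thus the V-states with corners of the
Euler equation have no counterpart in this range. The result is local
and holds in any analytic ambient flow, and in that form it fails for
every $\alpha<1$.
\end{abstract}
\tableofcontents

\section{Introduction}

The generalized surface quasi-geostrophic equations describe a scalar
$\theta$ on the plane which is carried by a velocity field of its own
making:
\begin{equation}\label{gsqg}
\partial_t\theta+v\cdot\nabla\theta=0,\qquad
v=-\nabla^\perp(K*\theta),\qquad K(x)=|x|^{-\alpha}.
\end{equation}
Here $\nabla^\perp=(-\partial_2,\partial_1)$ and $0<\alpha<2$. The case
$\alpha=1$ is the SQG equation, a model for atmospheric fronts and a
two dimensional analogue of the three dimensional Euler equations
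\cite{CMT}. The two dimensional Euler equation, in which
$K(x)=-\log|x|$, is regarded as the case $\alpha=0$.

A patch is a solution of the form $\theta=\chi_{D_t}$. It is a V-state
if $D_t=e^{it\Omega}D$ for some bounded open set $D$ and some real
number $\Omega$. Write
$$
U_D(x)=\int_D\frac{dy}{|x-y|^\alpha}.
$$
In the rotating frame the velocity is
$-\nabla^\perp(U_D+\Omega|x|^2/2)$, and $\partial D$ must consist of
streamlines. Hence the equation of the V-states is
\begin{equation}\label{vstate}
U_D(x)+\frac{\Omega}{2}|x|^2\quad\text{is constant on each component
of }\partial D.
\end{equation}
Since $U_D$ is continuous, \eqref{vstate} makes sense however rough $D$
may be. We take it as the definition (compare \cite{GPSY}).

For the Euler equation, V-states other than discs and ellipses were
computed by Deem and Zabusky \cite{DZ} and obtained by bifurcation by
Burbea \cite{B}. Hmidi, Mateu and Verdera \cite{HMV} proved that those
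close to the disc have $C^\infty$ boundary. They raised two questions.
How smooth is a V-state which is far from the disc? And what is the
nature of the singularities, such as the corners seen in the
computations of \cite{WOZ} and studied in \cite{O}? Much is now known
about both. Hassainia, Masmoudi and Wheeler \cite{HMW} continued the
branches globally and proved analyticity of the boundary along them.
Wang, Zhang and Zhou \cite{WZZ} showed that the singular points of a
Lipschitz V-state are corners of $90^\circ$, and Huang, Tong and Zheng
\cite{HTZ} constructed V-states which have such corners.

For \eqref{gsqg}, V-states near the disc were found by Hassainia and
Hmidi \cite{HH} when $\alpha<1$ and by Castro, C\'ordoba and
G\'omez-Serrano \cite{CCG1} when $1\le\alpha<2$. The latter authors
proved that these V-states have smooth, and in fact analytic, boundary
\cite{CCG1,CCG2}. Recently Bai, Xue and Xue \cite{BXX} studied
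travelling pairs of patches in contact along a segment. For $\alpha<1$
they showed that energy maximizing pairs are analytic away from the
contact corners, and for $\alpha\ge1$ that there are no such pairs of
graph type. We know of no result on the two questions above for general
V-states with $\alpha\geq1$. In this range $U_D$ is not Lipschitz and
the velocity is infinite even on a smooth boundary, so the implicit
function theorem does not apply to \eqref{vstate}. Moreover $D$ is not
known to lie on one side of the level set in \eqref{vstate}, nor to
minimize anything. This separates the problem from the fractional
unstable obstacle problem studied in \cite{AS}.

Our main result addresses both questions for all $1\le\alpha<2$. It
implies that \emph{a V-state bounded by Ahlfors regular Jordan curves
is real analytic near each boundary point, unless its density at that
point exists and equals $0$ or $1$}. So there are no corners, of any
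angle. Every Lipschitz or chord-arc V-state is analytic, and for SQG so
is every V-state bounded by a quasicircle, which a priori may have
infinite length. The only singularities left are of the nature of a
cusp. We do not decide whether these occur.

In section 2 we put the problem in a local form, which also covers
stationary and translating patches. In section 3 we show that a
boundary which lies in a thin strip is an analytic graph. The step from
flat to Lipschitz is done by doubling the variables, in the manner of
Ishii and Lions \cite{IL}. It takes the place of the improvement of
flatness used for nonlocal minimal surfaces \cite{CRS}, and it works at
$\alpha=1$, where the linearized operator has only logarithmic order.
Analyticity comes from the method of localized translations of
\cite{An,EPS}, which is also used in \cite{BXX}. In section 4 we prove
the main theorem. As in \cite{MW,WZZ}, the starting point is a
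monotonicity formula of Weiss type \cite{W}. Formulas of this kind for
the Caffarelli--Silvestre extension \cite{CS} appear in
\cite{ALP,AS,BXX}. Here one has to be derived from \eqref{vstate} alone.
At the end we show that the local theorem is false for every
$\alpha<1$.

The letters $C$ and $c$ stand for positive constants, possibly
different from one line to the next, which are always allowed to depend
on $\alpha$.

\section{Steady boundaries and their rescalings}

From now on, except in the final proposition,
$$
1\le\alpha<2,\qquad \beta=2-\alpha\in(0,1].
$$
Let $D$ be a bounded Jordan domain with boundary $\Gamma$. We say that
$\Gamma$ is \emph{steady near} $p\in\Gamma$ if there is a function $P$,
real analytic near $p$, such that
\begin{equation}\label{steady}
u:=U_D+P\quad\text{vanishes on $\Gamma$ in a neighborhood of $p$.}
\end{equation}
The potential of a domain is analytic off its boundary. Hence
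\eqref{steady} holds at every boundary point of any finite system of
patches, with arbitrary strengths and disjoint Jordan boundaries, which
is stationary, rotates or translates. We take $p=0$.

We extend $u$ to the half-space of points $X=(x,z)$, $x\in\R^2$,
$z\ge0$. Set $K(X)=|X|^{-\alpha}$, identify $y\in\R^2$ with $(y,0)$,
and define near the origin
$$
u(X)=\int_DK(X-y)\,dy+\sum_{k\ge0}
\frac{(-1)^kz^{2k}\Delta^kP(x)}{\prod_{j=1}^k2j(2j-2+\alpha)}.
$$
The series converges because $P$ is analytic and the denominator is at
least $(2k)!$. By differentiation, for $z>0$,
\begin{equation}\label{ext}
\operatorname{div}(z^{\alpha-1}\nabla u)=0,\qquad
g_z:=-\frac{z^{\alpha-1}}{2\pi}\partial_zu(\cdot,z)=p_z*\chi_D+O(z^\alpha).
\end{equation}
The error is measured in $C^1$, and
$p_z(x)=\frac{\alpha}{2\pi}z^\alpha(|x|^2+z^2)^{-1-\alpha/2}$ is an
approximate identity.

We denote by $B_r$ the disc of radius $r$ about the origin, and by
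$B_r^+$ and $S_r$ the upper half-ball and hemisphere. Put
$$
D_r=D/r,\qquad\Gamma_r=\Gamma/r,\qquad u_r(X)=r^{-\beta}u(rX).
$$
To describe the limits as $r\to0$ we need potentials of functions
$0\le h\le1$ with unbounded support. We set
\begin{align*}
\cU h(X)&=\int h(y)\big(K(X-y)-K(y)\big)\,dy&&\text{if }\alpha>1,\\
\cU h(X)&=\int h(y)\Big(K(X-y)-K(y)-\frac{x\cdot y}{|y|^3}\chi_{\{|y|>1\}}\Big)\,dy
&&\text{if }\alpha=1.
\end{align*}
For $X$ in a bounded set, the kernel and its gradient in $X$ are
$O(|y|^{-\alpha-1})$ at infinity in the first case and $O(|y|^{-3})$ in
the second. The kernel depends continuously on $X$ with values in
$L^1(\R^2)$. Consequently, on bounded sets and uniformly in $h$,
\begin{equation}\label{bounds}
|\cU h|\le C,\qquad|\nabla\cU h|\le Cz^{1-\alpha}(1+|\log z|).
\end{equation}
For the same reasons, if $h_n\to h$ in the weak-$*$ sense, then
$\cU h_n\to\cU h$ locally uniformly and the gradients converge
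pointwise in $\{z>0\}$. We also note two facts about the restriction of
$\cU h$ to the plane:
\begin{equation}\label{plane}
\cU1=0,\qquad
\Delta\,\cU h(x)=\alpha^2\int\frac{h(y)\,dy}{|x-y|^{\alpha+2}}
\quad\text{for }x\notin\operatorname{supp}h.
\end{equation}
The first holds because $U_{B_N}(x)-U_{B_N}(0)=O(N^{-\alpha})$ as
$N\to\infty$.

Since $u(0)=0$, a change of variables gives
\begin{equation}\label{resc}
u_r(X)=b(r)\cdot x+\cU\chi_{D_r}(X)+o(1),\qquad r\to0.
\end{equation}
Here the error tends to $0$ in $C^1$ on bounded sets, and
$$
b(r)=0\quad\text{if }\alpha>1,\qquad
b(r)=\nabla P(0)+\int_{D\setminus B_r}\frac{y}{|y|^3}\,dy\quad\text{if }\alpha=1.
$$
In the same way, if $Q$ is a fixed rectangle and $r$ is small, then
inside $Q$
\begin{equation}\label{local}
u_r=U_{D_r\cap Q}+P_r,\qquad\nabla P_r=b(r)+O(1),
\end{equation}
where $P_r$ is analytic and the bound is uniform on compact subsets of
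the interior of $Q$. The vector $b(r)$ need not be bounded. This is the
special feature of SQG.

\section{Analyticity of flat boundaries}

Let $R=[-3,3]\times[-1,1]$, $R'=[-2,2]\times[-\frac12,\frac12]$ and
$\mathbf e=(0,1)$. The purpose of this section is the following
statement, in which no regularity of the set is assumed.

\begin{teor}\label{flat}
For each $M>0$ there is $\ep=\ep(\alpha,M)>0$ with the following
property. Let $E$ be an open set such that
$$
\overline E\cap R\subset\{x_2\le\ep\},\qquad R\setminus E\subset\{x_2\ge-\ep\}.
$$
Let $P$ be real analytic near $R'$, with
$|\nabla P+\lambda\mathbf e|\le M$ on $R'$ for some $\lambda\ge0$, and
suppose that
$$
U_{E\cap R}+P=0\quad\text{on }\partial E\cap R'.
$$
Then $\partial E\cap[-1,1]^2$ is the graph of a function $f$ which is
real analytic on $(-1,1)$, with $|f'|\le1$.
\end{teor}

Note that $\ep$ does not depend on $\lambda$. We prove successively
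that $\partial E$ is a Lipschitz graph, that its tangent is H\"older
continuous, and that it is analytic.

\subsection{The boundary is a Lipschitz graph}
Fix $0<L\le1/4$. We claim that if $\ep$ is small in terms of $\alpha$,
$M$ and $L$, then
\begin{equation}\label{cone}
x_2-y_2\le L|x_1-y_1|\quad\text{for }x\in\overline E\cap[-1,1]^2,\
y\in[-1,1]^2\setminus E.
\end{equation}
This means that, in $[-1,1]^2$, the set $E$ is the region below the
graph of an $L$-Lipschitz function.

Let $\zeta(s)=8\ep(|s|-1)_+^2$, and let $\kappa$ be the maximum of
$$
x_2-y_2-L|x_1-y_1|-\zeta(x_1)-\zeta(y_1),\qquad
x\in\overline E\cap R,\ y\in R\setminus E.
$$
Suppose that \eqref{cone} fails. Then $\kappa>0$. Let $(x,y)$ be a
maximizing pair and set
$$
a=x-y,\qquad\tau=a_2-L|a_1|=\kappa+\zeta(x_1)+\zeta(y_1),\qquad\rho=\sqrt\tau.
$$
We have $-\ep\le y_2<x_2\le\ep$. So $0<\tau\le2\ep$, which forces
$|x_1|,|y_1|\le3/2$. Both points lie on $\partial E$, as otherwise we
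could move $x$ up or $y$ down. Split the kernel as $K=K_0+K_1$, with
$K_1=\min(K,\rho^{-\alpha})$. The equation at $x$ and $y$ gives
\begin{equation}\label{zero}
0=T_0+T_1+P(x)-P(y),\qquad
T_j=K_j*\chi_{E\cap R}(x)-K_j*\chi_{E\cap R}(y).
\end{equation}
Since $a_2>0$ and $\lambda\ge0$, we have $P(x)-P(y)\le M|a|$.

Consider $T_0$. At $x_1$ and $y_1$ we have
$|\zeta'|=(32\ep\zeta)^{1/2}\le C\sqrt\ep\,\rho$, and
$\zeta''\le16\ep$ everywhere. Hence for $0<|t|\le\rho$
$$
\zeta(x_1+t)-\zeta(x_1)+\zeta(y_1+t)-\zeta(y_1)<s(t):=C\sqrt\ep\,\rho|t|.
$$
Let $|w|\le\rho$ and $w_1\neq0$. By the maximality of $(x,y)$, if
$x+w\in E$ then $y+w-s(w_1)\mathbf e\in E$. The shear
$w\mapsto w-s(w_1)\mathbf e$ preserves area, and the total variation of
$K_0(w_1,\cdot)$ is at most $2|w_1|^{-\alpha}$. Therefore
\begin{equation}\label{T0}
T_0\le\int|K_0(w+s(w_1)\mathbf e)-K_0(w)|\,dw
\le2\int_{-\rho}^\rho\frac{s(t)}{|t|^{\alpha}}\,dt
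\le C\sqrt\ep\,\tau\rho^{1-\alpha}.
\end{equation}

For $T_1$ we compare $E$ with $E_0=R\cap\{w:w_2<g(w_1)\}$, where
$$
g(t)=\max\{w_2-\zeta(w_1)-L|w_1-t|:w\in\overline E\cap R\}.
$$
The function $g$ is $L$-Lipschitz and $-33\ep\le g\le\ep$ on $[-3,3]$.
By the definitions of $g$ and $\kappa$,
\begin{equation}\label{layer}
w_2\le g(w_1)+\zeta(w_1)\ \text{ on }\overline E\cap R,\qquad
w_2\ge g(w_1)-\zeta(w_1)-\kappa\ \text{ on }R\setminus E.
\end{equation}
Let $q$ be a point of the segment $[y,x]$. By \eqref{layer},
$g(x_1)\ge x_2-\tau$ and $g(y_1)\le y_2+\tau$. As $a_2\ge L|a_1|$, it
follows that $|g(q_1)-q_2|\le\tau$. By convexity
$\zeta(q_1)\le\tau$, and so $\zeta(q_1+t)+\kappa\le C(\rho+|t|)^2$.
Using \eqref{layer} and $|\nabla K_1(w)|\le C(\rho+|w|)^{-\alpha-1}$ we
get
$$
|\nabla K_1*(\chi_{E\cap R}-\chi_{E_0})(q)|
\le C\int_{-5}^5(\rho+|t|)^{1-\alpha}dt\le C.
$$
The divergence theorem on $E_0$ now yields
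$$
a\cdot\nabla K_1*\chi_{E\cap R}(q)\le C|a|
-\int_{-3}^3K_1\big(q-(t,g(t))\big)\,\big(a_2-a_1g'(t)\big)\,dt.
$$
The integrand is positive, because $a_2-a_1g'\ge\tau$. The interval
$|t-q_1|\le\rho$ contributes at least $c\tau\rho^{1-\alpha}$. On an
interval $[q_1+l,q_1+2l]$ with $2\sqrt\ep\le l\le1/2$ the kernel is at
least $cl^{-\alpha}\ge c/l$, while the integral of $a_2-a_1g'$ is at
least
$$
a_2l-34\ep|a_1|\ge a_2(l-34\ep/L)\ge a_2l/2.
$$
There are at least $c\log(1/\ep)$ disjoint intervals of this type, none
of which meets the first interval. This is where $\alpha\ge1$ is used.
Averaging over $q$ we obtain
$$
T_1\le C|a|-c\tau\rho^{1-\alpha}-ca_2\log(1/\ep).
$$
Since $|a|\le2a_2/L$, this estimate together with \eqref{zero} and
\eqref{T0} gives
$$
0\le(C\sqrt\ep-c)\tau\rho^{1-\alpha}
+a_2\Big(\frac{C(1+M)}L-c\log\frac1\ep\Big).
$$
This is false for small $\ep$, and \eqref{cone} is proved.

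\subsection{The equation of the graph}
It remains to show that $f$ is analytic if $L=L(\alpha)$ is small
enough. Take a point of the graph over $(-1,1)$, move it to the origin
and dilate, so that in $[-2,2]\times[-1,1]$ the set $E$ is the region
below the graph of an $L$-Lipschitz function $f$ with $f(0)=0$. In the
rest of this section $x$ and $y$ are real numbers. Let
$$
G(q)=\int_0^q\frac{ds}{(1+s^2)^{\alpha/2}}.
$$
The potential at $(x,\xi)$ of this region is the potential of the
rectangle $[-2,2]\times[-1,\xi]$ plus
$$
\int_{-2}^2G\Big(\frac{f(y)-\xi}{|y-x|}\Big)|y-x|^{1-\alpha}dy.
$$
The potential of the rectangle is analytic in $(x,\xi)$, because
$\int_0^A\int_0^BK$ is an analytic function of $A,B>0$. So is the
potential of the rest of the set. Thus
\begin{equation}\label{graph}
\int_{-2}^2G\Big(\frac{f(y)-f(x)}{|y-x|}\Big)|y-x|^{1-\alpha}dy=F(x,f(x)),
\qquad|x|\le1,
\end{equation}
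with $F$ analytic near $[-1,1]\times[-\frac12,\frac12]$. We have to
prove that $f$ is analytic at $0$. A further dilation preserves $L$ and
the form of \eqref{graph}.

We will use the notation
\begin{gather*}
\delta_h\varphi(x)=\varphi(x+h)-\varphi(x),\qquad
\Delta_h=\delta_h+\delta_{-h},\qquad Q_t=\delta_t/t,\\
d\nu(t)=\operatorname{sgn}(t)|t|^{1-\alpha}dt,\qquad
m(h)=\int_h^1\frac{dt}{t^{\alpha}}.
\end{gather*}
Observe that $m(h)\ge ch^{1-\alpha}\ge c$ for $h\le1/2$. Write
$G(q)=q+H(q)$, so that $|H'|\le CL^2$ and $|H''|\le CL$ on $[-L,L]$.
The part $|y-x|\le\rho$ of the integral in \eqref{graph} equals
\begin{equation}\label{near}
-\Lambda_\rho f+\int_{-\rho}^\rho H(Q_tf)\,d\nu(t),\qquad\text{where}\quad
\Lambda_\rho\varphi(x)=\int_{-\rho}^\rho\frac{\varphi(x)-\varphi(x+t)}{|t|^\alpha}\,dt.
\end{equation}

\subsection{Two lemmas on second differences}
Fix $0<\gamma<1$ and let $\omega(h)=(h+\eta)^\gamma$, with $\eta\ge0$.
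The constants in this subsection may depend on $\gamma$ but not on
$\eta$. The first lemma controls nonlinear terms.

\begin{lemma}\label{upper}
Let $0<h\le\rho\le1/4$. Let $\varphi$ be continuous on
$I=[x-2\rho,x+2\rho]$, and suppose that
$|\Delta_s\varphi(y)|\le Ss\,\omega(s)$ whenever $[y-s,y+s]\subset I$.
Then
$$
\int_{-\rho}^\rho\Big(|\Delta_hQ_t\varphi(x)|
+\min\Big(1,\frac h{|t|}\Big)|\delta_{\pm h}Q_t\varphi(x)|\Big)|t|^{1-\alpha}dt
\le CSh\,\omega(h)m(h).
$$
\end{lemma}

\begin{proof}
On an interval $J\subset I$, the function $\varphi$ differs from its
affine interpolant at the endpoints by at most $S|J|\omega(|J|)$. To
see this, take the second difference which is centered at a point where
the error is largest and reaches the nearest endpoint. Iterating, we
find that the slopes of $\varphi$ over two intervals $J'\subset J$
differ by at most $CS\omega(|J|)(1+\log(|J|/|J'|))$.

For $|t|\le h$ this gives
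$|\delta_{\pm h}Q_t\varphi|\le CS\omega(h)(1+\log(h/|t|))$. So this
range contributes at most $CS\omega(h)h^{2-\alpha}$. For $|t|\ge h$ we
have $|\Delta_hQ_t\varphi|\le2Sh\omega(h)/|t|$, which contributes at
most $4Sh\omega(h)m(h)$. In the same range
$$
|\delta_{\pm h}Q_t\varphi|=\frac h{|t|}|\delta_tQ_{\pm h}\varphi|
\le CS\omega(h)\Big(\frac{|t|}h\Big)^{\gamma-1}\Big(1+\log\frac{|t|}h\Big).
$$
As $\gamma<\alpha$, this contributes at most $CS\omega(h)h^{2-\alpha}$.
\end{proof}

The second lemma says that $\Lambda_\rho$ gains the same factor $m(h)$.
Let $d=d(x)=1-|x|$ and, for $\varphi$ defined on $[-1,1]$,
$$
S(\varphi)=\sup\Big\{\frac{d(x)^4|\Delta_h\varphi(x)|}{h\,\omega(h)}:0<h\le d(x)\Big\}.
$$

\begin{lemma}\label{lower}
There is $\theta_0=\theta_0(\alpha,\gamma)>0$ with the following
property. Let $\varphi$ be a real Lipschitz function on $[-1,1]$ with
$S=S(\varphi)<\infty$. Suppose that for all $|x|<1$ and
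$0<h\le\rho:=d(x)/4$,
\begin{equation}\label{hyp}
|\Lambda_\rho\Delta_h\varphi(x)|\le(2m(\rho)+B)|\Delta_h\varphi(x)|
+(\theta_0S+B')\,d^{-4}h\,\omega(h)m(h).
\end{equation}
Then $S\le C(B'+\Lip\varphi)$, with $C=C(\alpha,\gamma,B)$.
\end{lemma}

\begin{proof}
We may assume $S>0$. Choose $h$ such that the maximum of
$d^4|\Delta_h\varphi|$ over $\{d\ge h\}$ is at least $Sh\omega(h)/2$,
and let $x$ be a point where it is attained. Let
$w=\pm\Delta_h\varphi$, with the sign chosen so that $w(x)>0$. We will
fix a large $N=N(\alpha,\gamma)$ and a small $c_0=c_0(\alpha,B)$.

If $2Nh>c_0\rho^4$, then $S\le4d^4h^{-1}\Lip\varphi\le C\Lip\varphi$.
So assume that $2Nh\le c_0\rho^4$, and put $m_*=m(2Nh)$. Since
$\alpha\ge1$ we have $m(\rho^4)\ge4m(\rho)$ and
$m(c_0\rho)\ge\rho^{1-\alpha}\log(1/c_0)$. Thus
\begin{equation}\label{mstar}
m(\rho)\le\frac{m_*}4,\qquad1\le\rho^{1-\alpha}\le\frac{m_*}{\log(1/c_0)}.
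\end{equation}
Take a smooth even function $k$, supported in $\{Nh\le|t|\le\rho\}$ and
equal to $|t|^{-\alpha}$ for $2Nh\le|t|\le\rho/2$, with
$0\le k\le|t|^{-\alpha}$ and $|k''|\le C|t|^{-\alpha-2}$. By the choice
of $x$, we have $w(x+t)\le w(x)(1+C|t|/d)$ for $|t|\le\rho$. We use
this on the part $|t|^{-\alpha}-k(t)$ of the kernel and obtain
$$
\Lambda_\rho w(x)\ge w(x)\Big(\int k-C\rho^{1-\alpha}\Big)-\int w(x+t)k(t)\,dt.
$$
Now $\int k\ge2m_*-2m(\rho)-C\rho^{1-\alpha}$. If $c_0$ is small,
\eqref{mstar} gives
$$
\Lambda_\rho w(x)-(2m(\rho)+B)w(x)\ge\frac{m_*}2w(x)-\int w(x+t)k(t)\,dt.
$$
Because $\Delta_hk$ is even and has integral zero, the last integral
has modulus
\begin{align*}
\frac12\Big|\int\Delta_t\varphi(x)\,\Delta_hk(t)\,dt\Big|
&\le CSd^{-4}h^2\int_{Nh/2}^{2\rho}\frac{\omega(t)}{t^{\alpha+1}}\,dt\\
&\le CN^{\gamma-1}Sd^{-4}h\,\omega(h)m_*.
\end{align*}
Finally $m(h)\le C_Nm_*$. Inserting all this in \eqref{hyp} and
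dividing by $d^{-4}h\omega(h)m_*$, we arrive at
$$
S/4\le CN^{\gamma-1}S+C_N(\theta_0S+B').
$$
It suffices to choose $N$ large and then $\theta_0$ small.
\end{proof}

\subsection{H\"older continuity of $f'$}
Take $\gamma=2/3$ and $\eta>0$, so that $S=S(f)$ is finite. Fix $x$,
$\rho=d(x)/4$ and $h\le\rho$. We split the integral in \eqref{graph} at
distance $\rho$ and apply $\Delta_h$ at $x$, keeping $\rho$ fixed.

The hypothesis of Lemma \ref{upper} holds with constant $16d^{-4}S$.
Also $|\delta_{\pm h}Q_tf|\le2L\min(1,h/|t|)$. So Taylor's formula and
Lemma \ref{upper} give
$$
\int_{-\rho}^\rho|\Delta_hH(Q_tf)(x)|\,|t|^{1-\alpha}dt
\le CL^2Sd^{-4}h\,\omega(h)m(h).
$$
The far part of the integral is $F_\rho(x,f(x))$, where
$$
F_\rho(x,\xi)=\int_{|y|\le2,\ |y-x|>\rho}
G\Big(\frac{f(y)-\xi}{|y-x|}\Big)|y-x|^{1-\alpha}dy.
$$
We have $|\partial_\xi F_\rho|\le2m(\rho)+4$. Since $f$ is Lipschitz,
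$\nabla F_\rho$ is Lipschitz with constant $C\rho^{-\alpha}$. Hence
$$
|\Delta_h[(F_\rho-F)(\cdot,f)](x)|\le(2m(\rho)+B)|\Delta_hf(x)|+Bd^{-2}h^2,
$$
with $B$ depending on $F$. In view of \eqref{near}, $f$ satisfies
\eqref{hyp} as soon as $CL^2\le\theta_0$, with $B$ and $B'$ independent
of $\eta$. By Lemma \ref{lower}, $S(f)$ stays bounded as $\eta\to0$.
Therefore $|\Delta_hf|\le Ch^{5/3}$ locally in $(-1,1)$, which means
that $f$ is locally of class $C^{1+2/3}$. After a dilation we may
assume that $f\in C^{1+2/3}([-2,2])$.

\subsection{Analyticity}
We need a form of the analytic implicit function theorem in which the
solution is known to exist and the derivative need not be onto.

\begin{lemma}\label{ift}
Let $\mathcal X$ and $\mathcal Y$ be complex Banach spaces. Let $\Phi$
be a holomorphic map from a neighborhood of the origin in
$\C\times\mathcal X$ into $\mathcal Y$, such that $\Phi(0,0)=0$ and
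$A=D_\psi\Phi(0,0)$ satisfies $\|\psi\|\le C\|A\psi\|$. Suppose that
$\Phi(\mu,\psi(\mu))=0$ for small real $\mu$, and that
$\psi(\mu)\to\psi(0)=0$ as $\mu\to0$. Then $\psi(\mu)$ is analytic at
$\mu=0$.
\end{lemma}

\begin{proof}
Write the equation as $A\psi=Z(\mu,\psi)$. Near the origin
$$
\|Z(\mu,\psi)-Z(\mu,\psi')\|\le C(|\mu|+\|\psi\|+\|\psi'\|)\|\psi-\psi'\|.
$$
So small solutions are unique, and $\psi(\mu)=O(\mu)$. Suppose that
$\psi(\mu)=p(\mu)+O(\mu^n)$, where
$p(\mu)=\sum_{1\le j<n}\psi_j\mu^j$. Then
$$
A(\psi-p)=Z(\mu,p)-Ap+O(\mu^{n+1}).
$$
The holomorphic function $Z(\mu,p)-Ap$ is therefore
$y_n\mu^n+O(\mu^{n+1})$, where $y_n$ is the coefficient of $\mu^n$ in
$Z(\mu,p(\mu))$. As $A$ is bounded below, the Cauchy criterion gives
$\mu^{-n}(\psi-p)=\psi_n+O(\mu)$ for some $\psi_n$ with $A\psi_n=y_n$.
This defines all the $\psi_n$, and $\|\psi_n\|\le C\|y_n\|$.

Let $Z^*(\mu,s)$ be a convergent scalar majorant of the Taylor series
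of $Z$ with $Z^*(0,0)=\partial_sZ^*(0,0)=0$. By induction,
$\|\psi_n\|$ is at most the $n$-th coefficient of the analytic solution
of $s=CZ^*(\mu,s)$, $s(0)=0$. Hence $\sum\psi_n\mu^n$ converges near
$0$. Its sum solves the equation, so it equals $\psi(\mu)$.
\end{proof}

Fix a small $0<l<1/4$ and a real function $\chi\in C_c^\infty(-l,l)$
with $\chi(0)=1$. Put $T(x)=x+\mu\chi(x)$. Let $\mathcal X$ be the
space of complex $C^{1+1/2}$ functions supported in $[-l,l]$. Let
$\mathcal Y$ be the space of continuous functions on $[-1,1]$ with
finite norm
$$
\|g\|_{\mathcal Y}=\|g\|_\infty+\sup_{0<h\le\min(d(x),1/4)}\frac{|\Delta_hg(x)|}{h^{3/2}m(h)}.
$$
It contains $C^{1+1/2}([-1,1])$. For small $\mu\in\C$ and small
$\psi\in\mathcal X$, set $\varphi=f+\psi$ and
\begin{gather*}
\Phi(\mu,\psi)(x)=\int_{-2-x}^{2-x}
\mathcal G\big(Q_t\varphi(x),\mu Q_t\chi(x),\mu\chi'(x+t)\big)\,d\nu(t)
-F(T(x),\varphi(x)),\\
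\mathcal G(q,a,b)=G\Big(\frac q{1+a}\Big)(1+a)^{1-\alpha}(1+b).
\end{gather*}
For real $\mu$ let $\psi(\mu)=f\circ T-f$. Replacing $x$ and $y$ by
$T(x)$ and $T(y)$ in \eqref{graph} shows that $\Phi(\mu,\psi(\mu))=0$.
Moreover $\psi(\mu)\to0$ in $\mathcal X$, because $f\in C^{1+2/3}$.
Since $\psi(\mu)(0)=f(\mu)$, Theorem \ref{flat} follows once we check
the other hypotheses of Lemma \ref{ift}. We now take $\gamma=1/2$ and
$\eta=0$.

\smallskip
\emph{The map $\Phi$ is holomorphic.} The function $\mathcal G$ is
holomorphic on a fixed polydisc containing its arguments. The last two
arguments are smooth in $x$, uniformly in $t$. So the second difference
of the integrand is at most
$$
C\Big(|\Delta_hQ_t\varphi|+\min(1,h/|t|)\sum_\pm|\delta_{\pm h}Q_t\varphi|+h^2\Big).
$$
By Lemma \ref{upper}, the part $|t|\le1/4$ of the integral is bounded
in $\mathcal Y$. The remaining part, written in the variable $y=x+t$,
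can be differentiated in $x$ and is bounded in $C^{1+1/2}$. So is
$F(T,\varphi)$. Thus $\Phi$ is bounded near the origin. Since
$\Phi(\mu,\psi)(x)$ is holomorphic for each $x$, and linear
combinations of point evaluations norm $\mathcal Y$, the map $\Phi$ is
holomorphic.

\smallskip
\emph{The derivative is injective.} We have
$$
A\psi(x)=\int_{-2}^2G'(Q_{y-x}f(x))\frac{\psi(y)-\psi(x)}{|y-x|^\alpha}\,dy
-\partial_\xi F(x,f(x))\psi(x).
$$
This is a real operator, so we may take $\psi$ real. Here
$\frac12\le G'\le1$. At a positive maximum $x$ of $\psi$,
$$
A\psi(x)\le-\big(m(2l)-\sup|\partial_\xi F|\big)\psi(x).
$$
Since $m(2l)\to\infty$ as $l\to0$, the right side is negative if $l$
was chosen small enough.

\smallskip
\emph{The derivative is bounded below.} Split the integral at distance
$\rho=d(x)/4$:
$$
A\psi=-\Lambda_\rho\psi+\int_{-\rho}^\rho H'(Q_tf)\,Q_t\psi\,d\nu(t)
+I_1-\big(I_2+\partial_\xi F(\cdot,f)\big)\psi.
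$$
Here $I_1$ and $I_2$ are the integrals over $|y-x|>\rho$ of
$G'\psi(y)|y-x|^{-\alpha}$ and of $G'|y-x|^{-\alpha}$. We have
$0\le I_2\le2m(\rho)+4$. For fixed $\rho$, the $C^{1+1/2}$ norms of
$I_1$ and $I_2$ are at most $C_f\rho^{-3}\|\psi\|_{C^1}$ and
$C_f\rho^{-3}$. For products we use the rule
$$
\Delta_h(g_1g_2)=g_1\Delta_hg_2+g_2\Delta_hg_1+\sum_\pm\delta_{\pm h}g_1\,\delta_{\pm h}g_2.
$$
With Lemma \ref{upper}, applied to both $\psi$ and $f$, it shows that
the second difference of the integral containing $H'$ is at most
$$
\big(CL^2S(\psi)d^{-4}+C_f\|\psi\|_{C^1}\big)h^{3/2}m(h).
$$
Therefore, if $L=L(\alpha)$ is small, $\psi$ satisfies \eqref{hyp} with
$B'=\|A\psi\|_{\mathcal Y}+C\|\psi\|_{C^1}$, where $B$ and $C$ depend
on $f$ and $F$. Since $\psi$ is supported in $[-\frac14,\frac14]$,
Lemma \ref{lower} gives
$$
\|\psi\|_{\mathcal X}\le C\big(\|A\psi\|_{\mathcal Y}+\|\psi\|_{C^1}\big).
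$$
The embedding $\mathcal X\subset C^1$ is compact and $A$ is injective,
so the last term can be dropped. This completes the proof of Theorem
\ref{flat}.

\section{Boundary regularity of V-states}

We return to the Jordan domain $D$ of section 2. A \emph{blow-up} of
$\Gamma$ at $p$ is a limit of the sets $(\Gamma-p)/r_n$, with
$r_n\to0$, in the local Hausdorff sense. We call $\Gamma$ \emph{tame
at} $p$ if
\begin{enumerate}
\item[(a)] for some $\sigma\in(\alpha-1,1]$, the set
$\{\dist(\cdot,\Gamma)<s\}$ has area $O(s^\sigma)$ as $s\to0$;
\item[(b)] each blow-up of $\Gamma$ at $p$ has zero area and contains
only finitely many rays issuing from the origin.
\end{enumerate}

There are two main examples. A rectifiable curve is tame at each point
$p$ such that its length in the disc of center $p$ and radius $r$ is
$O(r)$. Indeed, a disc of small radius $s$ centered on a curve contains
length at least $s$. This gives (a) with $\sigma=1$. It also shows that
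the $s$-neighborhood of a bounded part of a blow-up has area $O(s)$,
and (b) follows. Ahlfors regular curves, for which the length bound
holds uniformly, are thus tame at all points.

If $\alpha=1$, every quasicircle is tame at all points. It is porous,
which gives (a) for some $\sigma>0$. By the compactness of normalized
quasiconformal maps its blow-ups are quasiconformal images of a line,
which gives (b). We refer to \cite{P} for these classes of curves.

\begin{teor}\label{main}
Let $1\le\alpha<2$. Let $D$ be a bounded Jordan domain whose boundary
$\Gamma$ is steady near $p$ and tame at $p$. Then either $\Gamma$ is a
real analytic curve in a neighborhood of $p$, or the density of $D$ at
$p$ exists and is equal to $0$ or $1$.
\end{teor}

\begin{proof}[\it Outline of the proof]
Take $p=0$. A monotonicity formula shows that the limits of $u_r$ are
homogeneous, so that the limits of $D_r$ are unions of sectors. The
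potential of a set is superharmonic inside the set and subharmonic
outside. From this we deduce that a nontrivial limit vanishes only on
the edges of the sectors. Hence all of $\Gamma_r$ lies close to these
edges, where Theorem \ref{flat} applies. It follows that $\Gamma$
cannot turn back on its way to the origin. Being a Jordan curve, it
then accounts for only two edges. A single sector has to be a
half-plane, and Theorem \ref{flat} applies at the origin itself.

For SQG we must also allow $b(r)$ to be unbounded. Then $\Gamma_r$ is
automatically flat. If $D_r$ fills one side of it, the monotonicity
formula shows that this is the side required by Theorem \ref{flat}.
\end{proof}

We begin with the monotonicity formula. For small $r$ set
\begin{equation}\label{W}
W(r)=\int_{S_1}z^{\alpha-1}u_r\,(X\cdot\nabla u_r-\beta u_r)-2\pi\int_{D_r\cap B_1}u_r.
\end{equation}

\begin{lemma}\label{weiss}
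The function $W$ is locally absolutely continuous for small $r>0$, and
$$
W'(r)=\frac2{r^{4+\beta}}\int_{S_r}z^{\alpha-1}(X\cdot\nabla u-\beta u)^2.
$$
\end{lemma}

\begin{proof}
Let $\mathcal E(r)=\int_{B_r^+}z^{\alpha-1}|\nabla u|^2$, which is
finite by \eqref{bounds}, and let $V(r)=\int_{D\cap B_r}u$. Denote by
$u_\nu$ the radial derivative. By \eqref{ext}, the vector fields
$$
z^{\alpha-1}u\nabla u\qquad\text{and}\qquad
z^{\alpha-1}\big(|\nabla u|^2X-2(X\cdot\nabla u)\nabla u\big)
$$
have divergences $z^{\alpha-1}|\nabla u|^2$ and
$\alpha z^{\alpha-1}|\nabla u|^2$. We integrate over
$B_r^+\cap\{z>\tau\}$ and let $\tau\to0$. Since $g_\tau\to\chi_D$
boundedly off $\Gamma$, the first field gives
\begin{equation}\label{en}
\mathcal E=\int_{S_r}z^{\alpha-1}uu_\nu+2\pi V.
\end{equation}
By \eqref{bounds}, $z^\alpha|\nabla u|^2\to0$ uniformly as $z\to0$. So
the flux of the second field through the flat part of the boundary is
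$$
-4\pi\int_{|x|^2<r^2-\tau^2}g_\tau\;x\cdot\nabla_xu(x,\tau)\,dx+o(1).
$$
We integrate by parts in $x$. The term in which the derivative falls on
$g_\tau$ tends to zero, and this is where the equation is used. Indeed,
by \eqref{bounds}, $u$ is H\"older continuous of any order
$\beta'<\beta$, and it vanishes on $\Gamma$. Writing
$\delta=\dist(x,\Gamma)$, we have
$$
|u(x,\tau)|\le C(\tau+\delta)^{\beta'},\qquad
|\nabla g_\tau(x)|\le C\tau^\alpha(\tau+\delta)^{-\alpha-1}.
$$
The second bound holds because $\nabla p_\tau$ has integral zero. By
(a), summing over dyadic values of $\tau+\delta$,
$$
\int_{B_r}|u(x,\tau)|\,|\nabla g_\tau(x)|\,dx\le C\tau^{\beta'+\sigma-1}.
$$
As $\beta+\sigma>1$, this tends to $0$ for $\beta'$ close to $\beta$.
Thus for almost every $r$ the flux tends to $8\pi V-4\pi rV'$, and
$$
\alpha\mathcal E=r\mathcal E'-2r\int_{S_r}z^{\alpha-1}u_\nu^2+8\pi V-4\pi rV'.
$$
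Put $\mathcal F=\mathcal E-4\pi V$. The last identity and \eqref{en}
give
$$
r\mathcal F'-(2+\beta)\mathcal F=\int_{S_r}z^{\alpha-1}(2ru_\nu^2-2\beta uu_\nu).
$$
By \eqref{en} again,
$$
W=r^{-2-\beta}\mathcal F-\beta r^{-3-\beta}\int_{S_r}z^{\alpha-1}u^2.
$$
The derivative of $r^{-3-\beta}\int_{S_r}z^{\alpha-1}u^2$ is
$2r^{-4-\beta}\int_{S_r}z^{\alpha-1}u(ru_\nu-\beta u)$, and the formula
follows.
\end{proof}

Next we describe the homogeneous solutions. By a \emph{cone} we mean a
set $\mathcal C=\{re^{i\vartheta}:r>0,\ \vartheta\in\mathcal A\}$,
where $\mathcal A$ is a nonempty finite union of open arcs whose
closures are disjoint and do not cover the circle.

\begin{lemma}\label{cones}
Let $\mathcal C$ be a cone and let $u_0=b\cdot x+\cU\chi_{\mathcal C}$,
where $b=0$ if $\alpha>1$. Suppose that on the plane $u_0$ is
homogeneous of degree $\beta$ and vanishes on $\partial\mathcal C$.
Then $u_0>0$ in $\mathcal C$ and $u_0<0$ outside
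$\overline{\mathcal C}$. If $\mathcal C$ is a single sector, then
$\alpha>1$ and $\mathcal C$ is a half-plane.
\end{lemma}

\begin{proof}
Write $u_0=r^\beta\phi(\vartheta)$. If $\alpha=1$, a change of
variables gives
$$
u_0(tx)=tu_0(x)-t\log t\;x\cdot\int_{\mathcal A}e^{i\vartheta}d\vartheta,
$$
so the last integral vanishes. In particular $\mathcal A$ is not a
single arc and is not contained in a half-circle. If $\alpha>1$, then
$$
\phi(\vartheta)=\int_{\mathcal A}k(\vartheta-\vartheta')\,d\vartheta',\qquad
k(\vartheta)=\int_0^\infty\big(|1-te^{i\vartheta}|^{-\alpha}-t^{-\alpha}\big)t\,dt.
$$
The periodic function $k$ is even, integrable and strictly decreasing
on $(0,\pi)$. It has mean zero because $\cU1=0$. Hence
\begin{equation}\label{k}
\int_0^ak>0\ \text{ for }0<a<\pi,\qquad\int_0^ak<0\ \text{ for }\pi<a<2\pi.
\end{equation}
If $\mathcal A=(0,a)$, the condition $\phi(0)=0$ forces $a=\pi$. This
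proves the last assertion.

By \eqref{plane}, $\phi''+\beta^2\phi>0$ outside
$\overline{\mathcal A}$. Suppose that
$\{\phi>0\}\setminus\overline{\mathcal A}$ is not empty, and let $I$ be
one of its components. Then $\phi$ vanishes at the ends of $I$. If
$|I|<\pi/\beta$, there is a solution of $s''+\beta^2s=0$ which is
positive on $\overline I$. A multiple of it touches $\phi$ from above
inside $I$, contradicting the differential inequality. So $|I|\ge\pi$,
and $\mathcal A$ lies in the complementary arc $I^c$, of length at most
$\pi$. This is impossible if $\alpha=1$. If $\alpha>1$, \eqref{k} gives
$$
\int_I\phi=-\int_{\mathcal A}\int_{I^c}k(\vartheta-\vartheta')\,d\vartheta\,d\vartheta'<0,
$$
which is absurd. Thus $\phi\le0$ outside $\overline{\mathcal A}$. A zero
there would be a local maximum with $\phi''>0$, so in fact $\phi<0$.
Since $\cU1=0$, the same argument applies to $-u_0$ and the
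complementary cone.
\end{proof}

\begin{lemma}\label{blow}
Suppose that $\Gamma$ is not analytic near $0$. Then every sequence
$r_n\to0$ has a subsequence along which one of the following holds.
\begin{enumerate}
\item[(A)] $|D_{r_n}\cap B_1|/|B_1|$ tends to $0$ or to $1$, and
$W(0+)=0$.
\item[(B)] $b(r_n)$ is bounded, $W(0+)<0$, and there is a cone
$\mathcal C$ such that $\chi_{D_{r_n}}\to\chi_{\mathcal C}$ almost
everywhere and $\Gamma_{r_n}\to\partial\mathcal C$ in the local
Hausdorff sense.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $u_n$, $D_n$, $\Gamma_n$, $b_n$ for the objects at scale
$r_n$, and pass to subsequences freely. The limit
$W(0+)\in[-\infty,\infty)$ exists by Lemma \ref{weiss}.

\smallskip
\emph{Case 1: $|b_n|\to\infty$.} Then $\alpha=1$. By \eqref{resc} and
\eqref{bounds}, the functions $w_n=u_n-b_n\cdot x$ are locally bounded,
uniformly in $n$. Hence for each $N$ the set $\Gamma_n\cap B_N$ lies in
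the strip $\{|b_n\cdot x|\le C_N\}$, whose width tends to zero. Each of
the two parts of $B_N$ outside the strip is either contained in $D_n$
or disjoint from it. We may assume that the situation is the same for
all large $n$. It is then the same for all $N$.

Green's formula for the harmonic functions $b_n\cdot x$ and $w_n$ in
$B_1^+$, together with \eqref{ext}, gives
$$
\int_{S_1}(b_n\cdot x)(X\cdot\nabla w_n-w_n)=-2\pi\int_{D_n\cap B_1}b_n\cdot x.
$$
Therefore
\begin{equation}\label{Wb}
W(r_n)=\int_{S_1}w_n(X\cdot\nabla w_n-w_n)-2\pi\int_{D_n\cap B_1}w_n
-4\pi\int_{D_n\cap B_1}b_n\cdot x,
\end{equation}
and the first two terms are bounded.

If $D_n$ fills only the side where $b_n\cdot x<0$, then
$W(r_n)\to+\infty$, which contradicts Lemma \ref{weiss}. Suppose that
it fills only the side where $b_n\cdot x>0$. Rotate so that
$b_n=-|b_n|\mathbf e$. By \eqref{local}, whose bound is unaffected by
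the rotation, Theorem \ref{flat} applies for large $n$ with
$\lambda=|b_n|$. So $\Gamma$ is analytic near $0$, contrary to our
assumption.

Thus $D_n$ fills both sides or neither, and $w_n$ tends to $\cU1$ or to
$0$. Both limits are homogeneous of degree $1$ and vanish on the plane.
By dominated convergence the first two terms of \eqref{Wb} tend to $0$.
The third is $O(1/|b_n|)$, because only the strip contributes to it.
Hence (A) holds.

\smallskip
\emph{Case 2: $b_n\to b$.} We may assume that $\Gamma_n$ converges to a
blow-up $\Gamma_0$. We may also assume that $\chi_{D_n}$ converges on
each component of $\R^2\setminus\Gamma_0$ to one of the constants $0$
and $1$. By (b), this defines a limit $h$ almost everywhere. Then
$u_n\to u_0=b\cdot x+\cU h$ locally uniformly, and $u_0=0$ on
$\Gamma_0$.

By \eqref{bounds} the numbers $W(r_n)$ are bounded, so $W(0+)$ is
finite. For $0<s<t$, Lemma \ref{weiss} gives
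$$
2\int_{B_t^+\setminus B_s^+}\frac{z^{\alpha-1}(X\cdot\nabla u_n-\beta u_n)^2}{|X|^{4+\beta}}
=W(tr_n)-W(sr_n)\longrightarrow0.
$$
By Fatou's lemma $u_0$ is homogeneous of degree $\beta$. Dominated
convergence in \eqref{W} then yields
\begin{equation}\label{W0}
W(0+)=-2\pi\int_{B_1}u_0h.
\end{equation}
Off $\Gamma_0$, the function $h$ is the boundary value of
$-z^{\alpha-1}\partial_zu_0/2\pi$. So it is homogeneous of degree $0$.
If a ray from the origin is not contained in $\Gamma_0$, then $h$ is
constant near one of its points, and hence almost everywhere in a
sector around it. By (b) this applies to all but finitely many rays.

If $h$ is constant, then $u_0=b\cdot x$ on the plane and \eqref{W0}
gives (A). Otherwise $h=\chi_{\mathcal C}$ for a cone $\mathcal C$ with
$\partial\mathcal C\subset\Gamma_0$. By Lemma \ref{cones}, the zero set
of $u_0$ in the plane is exactly $\partial\mathcal C$. Hence
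$\Gamma_0=\partial\mathcal C$. The same lemma and \eqref{W0} give
$W(0+)<0$, which is (B).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\Gamma$ is not analytic near $p=0$. If $W(0+)=0$, only
alternative (A) of Lemma \ref{blow} can occur. The continuous function
$r\mapsto|D\cap B_r|/|B_r|$ then has no limit points at $r=0$ other
than $0$ and $1$, so it converges to one of them. It remains to show
that $W(0+)\neq0$ is impossible. In that case only (B) occurs.

Take a sequence as in (B) and a point $q\in\partial\mathcal C$ with
$|q|=1$. Consider a small fixed rectangle, similar to $R$, centered at
$q$ and parallel to the ray through $q$. In it $\mathcal C$ coincides
with a half-plane. By \eqref{local}, Theorem \ref{flat} applies there
after a similarity, with $\lambda=0$, for all large $n$. So in a fixed
neighborhood of $q$ the curve $\Gamma_{r_n}$ is a graph over the ray,
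with slope at most $1$ and height tending to $0$. In particular $|x|$
is strictly monotone along this graph, and the graph crosses the unit
circle.

Parametrize an arc of $\Gamma$ around the origin by a homeomorphism
$t\mapsto x(t)$, with $x(0)=0$. We claim that $|x(t)|$ is strictly
monotone in a neighborhood of each small $t\ne0$. If this failed at
points $t_n\to0$, we could take $r_n=|x(t_n)|$ and a subsequence as in
(B) along which $x(t_n)/r_n\to q$. Then $q\in\partial\mathcal C$, and
the previous paragraph gives a contradiction.

It follows that $|x(t)|$ is strictly monotone on an interval on each
side of $t=0$. The rest of $\Gamma$ stays away from the origin. Thus
every small circle about the origin meets $\Gamma$ in exactly two
points. Since each ray of $\partial\mathcal C$ produces such a point,
$\mathcal C$ is a single sector. By Lemma \ref{cones} it is a
half-plane. But then Theorem \ref{flat} applies at the origin to a
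rotation of $D_{r_n}$, and $\Gamma$ is analytic near $0$. This
contradiction completes the proof.
\end{proof}

We now return to V-states. Recall that a chord-arc curve is an Ahlfors
regular quasicircle.

\begin{co}
Let $1\le\alpha<2$. Let $D$ be a V-state bounded by finitely many
disjoint Jordan curves, and let $\Gamma$ be one of them.
\begin{enumerate}
\item If $\Gamma$ is chord-arc, it is real analytic. In particular
every Lipschitz V-state, and every convex V-state, has real analytic
boundary.
\item If $\alpha=1$ and $\Gamma$ is a quasicircle, it is real analytic.
\item If $\Gamma$ is Ahlfors regular, it is real analytic near every
point at which $D$ does not have density $0$ or $1$. In particular the
only possible singularities of a piecewise $C^1$ boundary are cusps.
\item If $\Gamma$ is rectifiable, it is real analytic outside a closed
set of length zero.
\end{enumerate}
\end{co}

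\begin{proof}
By section 2, $\Gamma$ is steady near each of its points. In the first
three cases it is tame everywhere, and this gives (3). Each side of a
quasicircle occupies a fixed proportion of every small disc centered on
the curve, and this gives (1) and (2). At almost every point of a
rectifiable Jordan curve, the length in a disc of radius $r$ is $O(r)$
and the enclosed domain has density $1/2$. This gives (4).
\end{proof}

We finish by showing that the range of $\alpha$ in Theorem \ref{main}
is sharp. The function $J$ below also enters the equation for the
contact angle in \cite{BXX}.

\begin{prop}
For each $0<\alpha<1$ there is $\vartheta\in(0,\pi/2)$ such that the
boundary of the circular sector
$D=\{re^{it}:0<r<1,\ 0<t<\vartheta\}$ is steady near its vertex.
\end{prop}

\begin{proof}
The function
$$
J(\vartheta)=\int_0^\infty\big(|1-te^{i\vartheta}|^{-\alpha}-t^{-\alpha}\big)dt
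$$
is continuous on $[0,\pi/2]$, with $J(0)=1/(1-\alpha)>0$ and
$J(\pi/2)<0$. Let $\vartheta$ be a zero, and let $g(s)=U_D(s,0)$ for
small $s\ge0$. By the divergence theorem, $g'(s)$ is the sum of a
function analytic at $0$, which comes from the circular arc, and of
$\sin\vartheta$ times
$$
\int_0^1\frac{dt}{|s-te^{i\vartheta}|^\alpha}
=s^{1-\alpha}J(\vartheta)+\frac1{1-\alpha}
-\int_1^\infty\big(|s-te^{i\vartheta}|^{-\alpha}-t^{-\alpha}\big)dt.
$$
So $g$ extends analytically across $0$. By symmetry
$U_D(se^{i\vartheta})=g(s)$. Hence \eqref{steady} holds with
$P(s+te^{i\vartheta})=g(0)-g(s)-g(t)$.
\end{proof}

\begin{remark}
The hypothesis that the boundary be a Jordan curve is needed too. Let
$E=B_1\cap\{x_1x_2>0\}$. By symmetry $U_E-\frac12U_{B_1}$ vanishes on
both axes, and $U_{B_1}$ is analytic near the origin. Thus
\eqref{steady} holds for every $\alpha$, although $\partial E$ is a
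cross and $E$ has density $1/2$ at its center.
\end{remark}

\begin{thebibliography}{CCG2}

\bibitem[ALP]{ALP} M. Allen, E. Lindgren and A. Petrosyan, \emph{The
two-phase fractional obstacle problem}, SIAM J. Math. Anal. 47 (2015),
1879--1905.

\bibitem[AS]{AS} M. Allen and M. Smit Vega Garcia, \emph{The fractional
unstable obstacle problem}, Nonlinear Anal. 193 (2020), 111459.

\bibitem[An]{An} S. Angenent, \emph{Nonlinear analytic semiflows},
Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

\bibitem[BXX]{BXX} C. Bai, L. Xue and Z. Xue, \emph{Sharp existence
threshold and geometry of graph-type Sadovskii patches for the
generalized SQG equation}, arXiv:2612.35286.

\bibitem[B]{B} J. Burbea, \emph{Motions of vortex patches}, Lett. Math.
Phys. 6 (1982), 1--16.

\bibitem[CRS]{CRS} L. Caffarelli, J.-M. Roquejoffre and O. Savin,
\emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010),
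1111--1144.

\bibitem[CS]{CS} L. Caffarelli and L. Silvestre, \emph{An extension
problem related to the fractional Laplacian}, Comm. Partial
Differential Equations 32 (2007), 1245--1260.

\bibitem[CCG1]{CCG1} A. Castro, D. C\'ordoba and J. G\'omez-Serrano,
\emph{Existence and regularity of rotating global solutions for the
generalized surface quasi-geostrophic equations}, Duke Math. J. 165
(2016), 935--984.

\bibitem[CCG2]{CCG2} A. Castro, D. C\'ordoba and J. G\'omez-Serrano,
\emph{Uniformly rotating analytic global patch solutions for active
scalars}, Ann. PDE 2 (2016), Art. 1.

\bibitem[CMT]{CMT} P. Constantin, A. Majda and E. Tabak,
\emph{Formation of strong fronts in the 2-D quasigeostrophic thermal
active scalar}, Nonlinearity 7 (1994), 1495--1533.

\bibitem[DZ]{DZ} G. S. Deem and N. J. Zabusky, \emph{Vortex waves:
stationary ``V states'', interactions, recurrence, and breaking}, Phys.
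Rev. Lett. 40 (1978), 859--862.

\bibitem[EPS]{EPS} J. Escher, J. Pr\"uss and G. Simonett, \emph{A new
approach to the regularity of solutions for parabolic equations}, in
Evolution Equations, Dekker, New York, 2003, 167--190.

\bibitem[GPSY]{GPSY} J. G\'omez-Serrano, J. Park, J. Shi and Y. Yao,
\emph{Symmetry in stationary and uniformly rotating solutions of active
scalar equations}, Duke Math. J. 170 (2021), 2957--3038.

\bibitem[HH]{HH} Z. Hassainia and T. Hmidi, \emph{On the V-states for
the generalized quasi-geostrophic equations}, Comm. Math. Phys. 337
(2015), 321--377.

\bibitem[HMW]{HMW} Z. Hassainia, N. Masmoudi and M. H. Wheeler,
\emph{Global bifurcation of rotating vortex patches}, Comm. Pure Appl.
Math. 73 (2020), 1933--1980.

\bibitem[HMV]{HMV} T. Hmidi, J. Mateu and J. Verdera, \emph{Boundary
regularity of rotating vortex patches}, Arch. Ration. Mech. Anal. 209
(2013), 171--208.

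\bibitem[HTZ]{HTZ} D. Huang, J. Tong and X. Zheng, \emph{Uniformly
rotating vortex patches with 90-degree corners}, arXiv:2608.13134.

\bibitem[IL]{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of
fully nonlinear second-order elliptic partial differential equations},
J. Differential Equations 83 (1990), 26--78.

\bibitem[MW]{MW} R. Monneau and G. S. Weiss, \emph{An unstable elliptic
free boundary problem arising in solid combustion}, Duke Math. J. 136
(2007), 321--341.

\bibitem[O]{O} E. A. Overman II, \emph{Steady-state solutions of the
Euler equations in two dimensions II. Local analysis of limiting
V-states}, SIAM J. Appl. Math. 46 (1986), 765--800.

\bibitem[P]{P} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal
Maps}, Springer, Berlin, 1992.

\bibitem[WZZ]{WZZ} Y. Wang, G. Zhang and M. Zhou, \emph{Boundary
regularity of uniformly rotating vortex patches and an unstable
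elliptic free boundary problem}, Ann. Inst. H. Poincar\'e C Anal. Non
Lin\'eaire 43 (2026), 759--785.

\bibitem[W]{W} G. S. Weiss, \emph{Partial regularity for weak solutions
of an elliptic free boundary problem}, Comm. Partial Differential
Equations 23 (1998), 439--455.

\bibitem[WOZ]{WOZ} H. M. Wu, E. A. Overman II and N. J. Zabusky,
\emph{Steady-state solutions of the Euler equations in two dimensions:
rotating and translating V-states with limiting cases I. Numerical
algorithms and results}, J. Comput. Phys. 53 (1984), 42--71.

\end{thebibliography}

\end{document}
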